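\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Real}{Re}

\title{The limiting shape of the Betti numbers\\ of Higgs moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Betti numbers of the moduli space of stable Higgs bundles of coprime rank and degree are given by a sum over partitions. Hausel and Rodriguez-Villegas asked for the shape of the Betti numbers of large hyperk\"ahler varieties. They found the Airy distribution in another family, and the case of Higgs bundles remained open.

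We determine the limit law for every fixed genus $g\ge2$ as the rank $n$ tends to infinity. The cohomology lies at distance of order $n^{5/4}$ from the top degree. The law does not depend on $g$ and is not the Airy distribution: its moments are given by the perturbation series of the cubic anharmonic oscillator. We also obtain an exact formula for the total Betti number, which grows like $\kappa^n n^{-7/2}$ for an explicit $\kappa$. The proof resembles the coalescing saddle point analysis developed for random digraphs.
\end{abstract}

\section{Introduction}

Moduli spaces of Higgs bundles play a central part in gauge theory, integrable systems and the Langlands programme. Fix a smooth projective complex curve of genus $g\ge2$. Let $\mathcal M_n$ be the moduli space of stable Higgs bundles on it, of rank $n$ and degree coprime to $n$. It is smooth, of complex dimension $d_n=2(g-1)n^2+2$, and has no cohomology above degree $d_n$. We record its Betti numbers, from the top, by a polynomial and a random variable:
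\[
A_n(t)=\sum_{k\ge0} b_{d_n-k}(\mathcal M_n)\,t^k,
\qquad
\mathbb E\, t^{X_n}=\frac{A_n(t)}{A_n(1)} .
\]

\subsection{Historical background}

Ranks two and three were treated by Hitchin~\cite{Hit} and Gothen~\cite{Got}. Hausel and Rodriguez-Villegas~\cite{HRV08} conjectured a formula for all ranks. Schiffmann~\cite{Sch} found another one, and Mellit~\cite{Mel} proved that the two agree. These formulas involve heavy cancellation and do not show the size of the Betti numbers.

In~\cite[\S1.4]{HRV15}, Hausel and Rodriguez-Villegas asked how the Betti numbers of semiprojective hyperk\"ahler varieties behave beyond the range controlled by the Lefschetz theorem. Their main examples were toric hyperk\"ahler varieties, quiver varieties and the spaces $\mathcal M_n$. They observed that plots of large examples seem to approach similar continuous curves. They obtained the Airy distribution for the toric varieties attached to complete graphs, and predicted it for large quiver varieties.

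The Airy law also holds for non-commutative Hilbert schemes~\cite{Rei}. Hennecart~\cite{Hen} studied quivers with many arrows, and Choi and Kiem~\cite{CK} recently proved a Gaussian law for $\overline{\mathcal M}_{0,n}$. For $\mathcal M_n$, we know of no earlier result that gives a limit law, its scale, or the growth rate of $A_n(1)$.

\subsection{The analytic method}

Our proof resembles the scheme by which Dovgal, de Panafieu, Ralaivaosaona, Rasendrahasina and Wagner~\cite{DPRRW} analysed critical random digraphs; see also~\cite{FSS}. They write a generating function as a quotient of series with quadratic exponential weights. As the weight parameter $w$ tends to zero, an \emph{inner} saddle point is located by the tree function. At the singularity of the tree function two saddle points merge and the phase becomes cubic. An \emph{external} coefficient extraction then sees only this cubic model.

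The series of Hausel and Rodriguez-Villegas also has quadratic weights, but it has infinitely many summation indices. The saddle point therefore becomes a function, and a functional equation plays the part of the Gaussian integral of~\cite{DPRRW}. We show that this function is again governed by a tree function, with a cubic phase at its singularity. The local model is the cubic oscillator instead of the Airy equation.

Several tools come from physics. The observable $Y_\lambda$ and the cancellation of its residues are due to Nekrasov~\cite{Nek}. The limit in Section~\ref{s:symb} is that of Nekrasov and Shatashvili~\cite{NS}, for which functional equations were derived in~\cite{Pog}. The elliptic parametrisation is modelled on the solution of the $O(n)$ matrix model~\cite{EK}. The critical behaviour of local curves in~\cite{CGMPS} suggested which type of singularity to expect. We prove everything that we use from these works.

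\subsection{Our results}

We answer two questions.
\begin{itemize}
\item How large is the cohomology of $\mathcal M_n$?
\item In which degrees does it lie?
\end{itemize}
With $\xi=g+\sqrt{g^2-1}$, the first answer (Theorem~\ref{t:total}) is an exact formula, which gives
\[
A_n(1)\sim \mathrm{const}\cdot\kappa^n n^{-7/2},
\qquad
\kappa=4^{g-1}\xi^2\prod_{m\ge1}(1+\xi^{-2m})^{(2g-2)(\xi^m+\xi^{-m})}.
\]
The second answer (Theorem~\ref{t:law}) is that, for an explicit $\tau=\tau(g)$,
\[
\frac{X_n}{\tau n^{5/4}}\xrightarrow{\ d\ }X,
\qquad
\mathbb E X^r=-\frac{18\sqrt\pi\; r!\,E_r}{\Gamma\big(\frac{5r-6}4\big)}\quad(r\ge1).
\]
Here $\sum_r E_r\hbar^r=\hbar-\frac{11}{16}\hbar^2-\frac{465}{256}\hbar^3-\cdots$ is the formal ground state energy of $-\hbar^2\partial_s^2+s^2+s^3$.

\paragraph{Structure of the paper.}
Section~\ref{s:gf} introduces the generating functions, and Section~\ref{s:symb} derives the functional equation. Section~\ref{s:inner} solves it to all orders in $w$. Section~\ref{s:crit} studies the solution at the singularity, and Section~\ref{s:asym} extracts coefficients. Numerical values and open problems follow.

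\section{Generating functions}\label{s:gf}

\subsection{The sum over partitions}

Write $q=t^2$ and $y=v^2$. Let $a$ and $l$ be the arm and leg lengths of a cell of a partition $\lambda$. Set
\[
\Omega=\sum_\lambda \Omega_\lambda z^{|\lambda|},
\qquad
\Omega_\lambda=\prod_{\square\in\lambda}\frac{(t^{2a+1}+v^{2l+1})^{2g}}{(q^a-y^{l+1})(q^{a+1}-y^l)} .
\]
The degree of $\Omega_\lambda$ in $t$ is the quadratic form $(2g-2)\sum_i\lambda_i^2$.

Replace the numerator by $\prod_{i=1}^g(y^{l+1}-\alpha_iq^a)(y^l-\alpha_i^{-1}q^{a+1})$. The theorem of Schiffmann and Mellit \cite[\S1 and Theorem~1.1]{Mel} states that the logarithm of the resulting series is
\[
\sum_{k,m\ge1}\frac{\mathbb H_m(q^k,y^k,\alpha_1^k,\dots,\alpha_g^k)}{k(q^k-1)(1-y^k)}\,z^{km},
\]
where the $\mathbb H_m$ are Laurent polynomials and $\mathbb H_m(t^2,1,-t,\dots,-t)=A_m(t)$. Taking $\alpha_i=-tv$ gives
\begin{equation}\label{e:AB}
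B_n(t):=\lim_{v\to1}(q-1)(1-y)[z^n]\log\Omega
=\sum_{k\mid n}\frac{q-1}{k^2(q^k-1)}\,A_{n/k}\big(-(-t)^k\big).
\end{equation}
We also use $A_n(-1)=0$, which holds because the Jacobian acts on $\mathcal M_n$ with finite stabilisers.

\subsection{The cubic oscillator}

Let $\varphi_0(s)=s\sqrt{1+s}$. There are unique numbers $E_r$ and germs $\varphi_r$, holomorphic at $s=0$, such that
\begin{equation}\label{e:ric}
\sum_{i=0}^r\varphi_i\varphi_{r-i}-\varphi_{r-1}'=-E_r\qquad(r\ge1).
\end{equation}
Indeed, with $Q_r=\varphi_{r-1}'-\sum_{0<i<r}\varphi_i\varphi_{r-i}$, we must take $E_r=Q_r(0)$ and $\varphi_r=(Q_r-E_r)/(2\varphi_0)$. This is logarithmic perturbation theory~\cite{AA} for the cubic oscillator. Its coefficients were studied in~\cite{BD}.

\begin{lemma}\label{l:BW}
There is a constant $c$ such that $|E_r|\le c^r r!$ for all $r\ge1$.
\end{lemma}

\begin{proof}
Use the Nagumo norms $\|f\|_k=\sup_{1/4\le R<1/2}(\frac12-R)^k\max_{|s|\le R}|f(s)|$. They satisfy
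\[
\|f_1f_2\|_{j+k}\le\|f_1\|_j\|f_2\|_k,\qquad
\|f'\|_{k+1}\le e(k+1)\|f\|_k,\qquad
\Big\|\frac{f-f(0)}{\varphi_0}\Big\|_k\le12\|f\|_k .
\]
Put $x_r=\|\varphi_r\|_r/r!$. Both $x_r$ and $\|Q_r\|_r/r!$ are at most a constant times $x_{r-1}+\sum_{0<i<r}x_ix_{r-i}$. This Catalan-type recurrence allows at most exponential growth. Finally, $|E_r|\le4^r\|Q_r\|_r$.
\end{proof}

\section{Symbolic method for partitions}\label{s:symb}

\subsection{Adding a cell}

Give the cell in row $i$ and column $j$ the weight $\chi=q^{j-1}y^{i-1}$. Define
\[
S(x)=\frac{(q-x)(y-x)}{(1-x)(qy-x)},\qquad
Y_\lambda(x)=(1-x)\prod_{\square\in\lambda}S(x/\chi)
=\frac{\prod_{\text{addable}}(1-x/\chi)}{\prod_{\text{removable}}(1-x/(qy\chi))}.
\]
Note that $Y_\lambda(0)=1$, and that $Y_\lambda(x)=-x+O(1)$ at infinity.

\begin{lemma}\label{l:cell}
If $\lambda^+$ is obtained from $\lambda$ by adding a cell of weight $\chi$, then
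\[
\frac{\Omega_{\lambda^+}}{\Omega_\lambda}
=S(-tv)^g\,\frac{Y_\lambda(-tv\chi)^{2g}}{Y_{\lambda^+}(\chi)\,Y_\lambda(qy\chi)},
\qquad\text{where}\quad S(-tv)=\Big(\frac{t+v}{1+tv}\Big)^2 .
\]
\end{lemma}

\begin{proof}
Let $N_\lambda(s)=\prod_\square(q^a-sy^{l+1})(q^{a+1}-s^{-1}y^l)$, so that $\Omega_\lambda=N_\lambda(-1/(tv))^g/N_\lambda(1)$. Let $\mathsf B_\lambda$ be the sum of the weights of the cells of $\lambda$, and let $\mathsf A_\lambda=1-(1-q)(1-y)\mathsf B_\lambda$. A bar inverts $q$ and $y$. By \cite[Lemma~2.1]{Mel},
\[
\mathsf T_\lambda:=\sum_\square(q^{-a}y^{l+1}+q^{a+1}y^{-l})
=\bar{\mathsf B}_\lambda+qy\mathsf B_\lambda-(1-q)(1-y)\mathsf B_\lambda\bar{\mathsf B}_\lambda .
\]
Hence $\mathsf T_{\lambda^+}-\mathsf T_\lambda=\chi^{-1}\mathsf A_{\lambda^+}+qy\chi\bar{\mathsf A}_\lambda$.

Let $\mathsf P_s$ send an integer combination $\sum n_mm$ of monomials to $\prod(1-sm)^{n_m}$. Then
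\[
\mathsf P_s\bar{\mathsf A}_\lambda=Y_\lambda(s),\qquad
\mathsf P_s\mathsf A_\lambda=-sY_\lambda(1/s),\qquad
N_\lambda(s)=\mathsf P_s\mathsf T_\lambda\cdot\prod_{\square}(-\chi_\square/s).
\]
It follows that $N_{\lambda^+}(s)/N_\lambda(s)=Y_{\lambda^+}(\chi/s)\,Y_\lambda(sqy\chi)$. Take $s=1$ and $s=-1/(tv)$.
\end{proof}

\subsection{The saddle point}

Let $m_j$ be the number of rows of length $j$. Put $\eta_j=1-y^{m_j}$ for $j\ge1$, and $\eta_0=1$, and $h=1-v$. A \emph{statistic} is a formal power series $f$ in $h,\eta_1,\eta_2,\dots$ over $\mathbb K=\mathbb Q(t,x)$. It has a value $f(\lambda)\in\mathbb K[[h]]$ on each partition. We consider the quotient
\[
\langle f\rangle=\frac1\Omega\sum_\lambda f(\lambda)\,\Omega_\lambda z^{|\lambda|}\in\mathbb K((h))[[z]].
\]
If $\lambda'_k$ is the length of column $k$, then $y^{\lambda'_k}=\prod_{j\ge k}(1-\eta_j)$ is a statistic. With $x_k=xq^{-k}y^{-\lambda'_k}$, telescoping along columns gives, for every $N$,
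\begin{equation}\label{e:col}
Y_\lambda(x)=(1-xq^{-N})\prod_{k\le N}\frac{1-qx_k}{1-x_k}\prod_{k>N}\frac{(1-qx_k)(1-xq^{-k})}{(1-x_k)(1-xq^{1-k})}.
\end{equation}
The $k$-th factor of the last product equals $1$ when $\eta_k,\eta_{k+1},\dots$ vanish. So $Y_\lambda(x)$ is an invertible statistic.

\begin{lemma}\label{l:saddle}
There are series $\eta_j^*\in z^j\mathbb K[[z]]$ such that, for every statistic $f$, the quotient $\langle f\rangle$ has no pole at $h=0$ and $\langle f\rangle|_{h=0}=f(0,\eta^*)$. In particular, $f\mapsto\langle f\rangle|_{h=0}$ is multiplicative.
\end{lemma}

\begin{proof}
A cell can be added to column $j$ exactly when $\eta_{j-1}(\lambda)\ne0$. Its weight is $\chi=q^{j-1}y^{\lambda'_j}$. Insert \eqref{e:col} with $N=j+1$ in Lemma~\ref{l:cell}. All factors are invertible statistics, with two exceptions: $(1-y^{m_j+1})/(1-y)$ in $Y_\lambda(qy\chi)$, and $(1-y^{-1})/(1-y^{-m_{j-1}})$ in $Y_{\lambda^+}(\chi)$. The last denominator is absent when $j=1$. Hence there is a statistic $G_j$ with
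\[
\Omega_{\lambda^+}\,\eta_j(\lambda^+)=\Omega_\lambda\,\eta_{j-1}(\lambda)\,G_j(\lambda).
\]
Write $f=f_0(h)+\sum_{j\ge1}\eta_jf_j$. Adding the cell multiplies $1-\eta_j$ by $y$ and, if $j>1$, divides $1-\eta_{j-1}$ by $y$. So $f_j(\lambda^+)=\tilde f_j(\lambda)$ for a statistic $\tilde f_j\equiv f_j\pmod h$. Summing over $\lambda$ gives
\[
\langle f\rangle=f_0+z\sum_{j\ge1}\langle\eta_{j-1}G_j\tilde f_j\rangle,
\]
where the $j$-th summand is $O(z^{j-1})$. By induction on the power of $z$, no pole at $h=0$ appears, and this recurrence determines all values at $h=0$.

Let $\eta^*$ be the formal solution of $\eta_j=z\eta_{j-1}G_j(0,\eta)$. Evaluation at $(0,\eta^*)$ satisfies the same recurrence, which proves the claim.
\end{proof}

\subsection{Summary of the exact results}

Define
\[
Y(x)=\langle Y_\lambda(x)\rangle\big|_{h=0},\qquad
\mathcal E(x)=Y(tx)+z\,\frac{Y(-x)^{2g}}{Y(x/t)},\qquad
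J(f)=\int_0^{-\infty}f(x)\,\frac{dx}x .
\]

\begin{proposition}\label{p:eq}
Let $t>0$, $t\ne1$. The coefficients of $Y(x)-1+x$ as a series in $z$ are rational in $x$. They vanish at $0$, are bounded at $\infty$, and have poles only in $t^{\mathbb Z}$. The coefficients of $\mathcal E$ have finite poles only in $-t^{\mathbb Z}$. Moreover,
\begin{equation}\label{e:BJ}
\sum_{n\ge1}nB_n(t)z^n=\frac{t^2-1}{2\log t}\;J\Big(\log\frac{Y(x)}{1-x}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Each coefficient of the quotients used below is rational, with denominator a product of factors $q^i-y^j$ and $x\pm t^iv^j$. By Lemma~\ref{l:saddle} the factors $v-1$ cancel, so we may set $v=1$. This gives the statements on $Y$.

For generic $v>0$, consider
\[
\big\langle Y_\lambda(qyx)+zS(-tv)^g\,Y_\lambda(-tvx)^{2g}/Y_\lambda(x)\big\rangle .
\]
The positive poles of the summands are simple. They come from removable cells in the first term and addable cells in the second. Put $c=(1-q)(1-y)/(1-qy)$. As $x\to\chi$,
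\[
Y_{\lambda^+}(qyx)\sim\frac{c\,Y_\lambda(qy\chi)}{1-x/\chi},
\qquad
\frac1{Y_\lambda(x)}\sim\frac{-c}{Y_{\lambda^+}(\chi)(1-x/\chi)} .
\]
By Lemma~\ref{l:cell} the residues cancel in pairs. Setting $v=1$, using multiplicativity and replacing $x$ by $x/t$ gives the statement on $\mathcal E$.

As $R\to\infty$, we have $\int_0^R\log(1+x/b)\frac{dx}x=\frac12\log^2(R/b)+\frac{\pi^2}6+o(1)$. Hence $f_\lambda=\log(Y_\lambda/(1-x))$ satisfies
\[
-|\lambda|\log q\,\log y=J(f_\lambda)=-\int_0^{-\infty}f_\lambda'(x)\log|x|\,dx .
\]
Apply $\langle\cdot\rangle$, using $\langle|\lambda|\rangle=z\partial_z\log\Omega$, and let $v\to1$. Each coefficient of $\langle f'_\lambda\rangle$ is $O((1+|x|)^{-2})$ on the negative axis, uniformly for $v$ near $1$. So the limit passes under the integral, and multiplicativity gives \eqref{e:BJ}.
\end{proof}

From now on, $t=e^w$.

\begin{lemma}\label{l:unique}
There is an expansion $Y=\sum_{r\ge0}Y_r(x)w^r$. For some $z_0,\varepsilon_0>0$ and all $|z|<z_0$, the series $Y_r$ converge for $|x-1|>\frac14$. They are the only functions with the following two properties.
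\begin{enumerate}
\item[(i)] The functions $Y_0-1+x,Y_1,Y_2,\dots$ are holomorphic for $\frac14<|x-1|\le\infty$ and vanish at $0$, and $|Y_0-1+x|<\varepsilon_0$.
\item[(ii)] Each coefficient $[w^r]\mathcal E$ extends holomorphically to $|x-1|\le\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a Laurent series on the circle $|x-1|=R$, let $\Pi$ denote its polar part minus the value of that part at $0$. By Proposition~\ref{p:eq}, for each power of $z$ and $t$ close enough to $1$,
\[
Y(tx)-1+tx=-z\,\Pi\big[Y(-x)^{2g}/Y(x/t)\big].
\]
By induction on the power of $z$, the coefficients of $Y$ are holomorphic at $t=1$ for $x\ne1$. Given (i), condition (ii) is equivalent to the expansion of this equation in $w$.

Use the norm $\sum|f_k|R^k$ on Laurent series $\sum f_k(x-1)^k$, with $\frac14\le R\le\frac12$. The operator $\Pi$ is bounded uniformly in $R$. So is $f(x)\mapsto f(-x)$ on series without positive powers. For small $z$, the equation at order $w^0$ is therefore a contraction near $1-x$, holomorphic in $z$.

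At order $w^r$, the equation expresses $(1+z\mathcal L)Y_r$ through $Y_0,\dots,Y_{r-1}$ and their derivatives, where $\mathcal L$ is bounded and independent of $r$. These data have finite norm for every $R>\frac14$. Convergence and uniqueness follow by induction.
\end{proof}

Write $Y=Y_0\exp(\sum_{r\ge1}L_rw^r)$. Then \eqref{e:BJ} becomes
\begin{equation}\label{e:Jr}
\sum_{n\ge1}nB_n(e^w)z^n=\frac{e^{2w}-1}{2w}\sum_{r\ge0}J_r(z)w^r,
\qquad J_0=J\Big(\log\frac{Y_0}{1-x}\Big),\quad J_r=J(L_r).
\end{equation}

\section{Analysis of the inner problem}\label{s:inner}

\subsection{The tree function}

Put $\rho_c=1/\xi$ and $e_m=(\xi^{m+1}+\xi^{-m})/(\xi+1)$. Then
\[
e_{-1}=e_0=1,\qquad e_{m+1}+e_{m-1}=2ge_m,\qquad e_m+e_{m-1}=\xi^m+\xi^{-m}.
\]
In particular the $e_m$ are positive integers. For $|p|<1/\xi$, define
\[
C(p)=2\prod_{m\ge1}(1+p^m)^{\xi^m+\xi^{-m}},\qquad \Phi(p)=C(p)^{2g-2}.
\]
Our tree function is the solution of $T(z)=z\Phi(T(z))$. The series $\Phi$ has non-negative coefficients and is aperiodic. At $p_c=\rho_c^2$,
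\[
\frac{p_c\Phi'(p_c)}{\Phi(p_c)}=(2g-2)\sum_{m\ge1}m\xi^{-m}=1 .
\]
By \cite[Theorem~VI.6]{FS}, $T$ has a unique dominant singularity. It is of square-root type and lies at $z=p_c/\Phi(p_c)=1/\kappa$. Elsewhere in the closed disc of convergence, $|T(z)|<p_c$.

We use $\rho$ as the parameter, with $p=\rho^2$ and $z=p/\Phi(p)$, and we write
\begin{equation}\label{e:gamma}
\Delta_k=1-2gp^k+p^{2k}=(1-\xi p^k)(1-p^k/\xi),\qquad
\gamma_k=\frac{\rho^k(1+p^k)}{\Delta_k},\qquad c_k=(2g-2)\gamma_k .
\end{equation}

\subsection{The leading term}

Introduce a variable $\sigma=e^\zeta$ by
\[
x(\sigma)=\prod_{m\ge1}\Big(\frac{1+p^m}{1-p^m}\Big)^{\xi^m+\xi^{-m}-2}\;
\prod_{m\ge0}\frac{(1+\rho^{2m+1}\sigma)(1+\rho^{2m+1}/\sigma)}{(1-\rho^{2m+1}\sigma)(1-\rho^{2m+1}/\sigma)} .
\]
We have $x(1/\sigma)=x(\sigma)$ and $x(p\sigma)=-x(\sigma)$. Thus $x$ is an elliptic function of degree two on $\mathbb C^*/p^{2\mathbb Z}$, with simple critical points $\pm1$ and $\pm1/p$. Also $x(-1/\rho)=0$ and $x(1/\rho)=\infty$. Near the unit circle,
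\begin{equation}\label{e:u}
u:=\log x=\mathrm{const}+4\sum_{k\text{ odd}}\frac{\rho^k\cosh k\zeta}{k(1-p^k)} .
\end{equation}
For real $\rho>0$, the unit circle is mapped onto an interval $I\subset(0,\infty)$. The annulus $1<|\sigma|<1/p$ is mapped conformally onto the complement of $I\cup(-I)$, and the circle $|\sigma|=1/\rho$ onto the imaginary axis.

The words \emph{even} and \emph{odd} refer to $\sigma\mapsto1/\sigma$. A function is \emph{regular} if it is even and holomorphic near $|\sigma|=1$. It is \emph{admissible} if it has the form
\begin{equation}\label{e:adm}
L(\sigma)=\ell_0+\sum_{k\ge1}\ell_k(\sigma^{-k}+p^{2k}\sigma^k),\qquad 1<|\sigma|<|p|^{-2},
\end{equation}
and $L(\pm1/\rho)=0$. For real $\rho>0$, regular functions are the functions of $x$ holomorphic near $I$. Admissible functions are those holomorphic off $I$ that vanish at $0$ and $\infty$.

The substitution $x\mapsto-x$ becomes $L^*(\sigma)=L(\sigma/p)$, and $L^*$ is regular. The operator $\partial=x\,d/dx=u_\zeta^{-1}\partial_\zeta$ preserves parity and regularity, and commutes with $*$. It maps every function of the form \eqref{e:adm} to an admissible one. Rotating the ray of integration to the imaginary axis gives $J(L)=\int_{-1/\rho}^{1/\rho}L\,du$ along a half-circle. This defines $J$ on admissible functions for complex $\rho$ too.

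Define
\[
U(\sigma)=C\prod_{m\ge0}\big[(1-\rho^{2m+1}\sigma)(1-\rho^{2m+1}/\sigma)\big]^{-e_m},
\qquad W=-\rho\,C^{1-g}U^g .
\]
Both functions are regular, and $W^2=zU^{2g}$. Our candidate for the leading term, confirmed in Proposition~\ref{p:cont}, is
\[
Y_0(\sigma)=U(p\sigma)=-C\rho\sigma\prod_{m\ge0}(1-\rho^{2m+1}\sigma)^{-e_{m-1}}(1-\rho^{2m+1}/\sigma)^{-e_{m+1}} .
\]
For real $\rho>0$ it is a non-vanishing holomorphic function of $x\in\mathbb C\setminus I$. Substituting $\sigma=\mp1/\rho$ shows that $Y_0=1$ at $x=0$ and $Y_0\sim-x$ at $x=\infty$. We have $Y_0^*=U$. The recurrence for $e_m$ gives
\begin{equation}\label{e:psi}
Y_0=We^{\psi_0},\qquad
\psi_0=\zeta-\sum_{k\ge1}\frac{c_k}k\sinh k\zeta,
\end{equation}
because $c_k=\sum_{m\ge0}(e_{m+1}-e_{m-1})\rho^{(2m+1)k}$. The function $\psi_0$ plays the part of the phase.

\begin{lemma}\label{l:zeros}
Let $0<|\rho|\le\rho_c$. Then $\sum_k|c_k|\le1$, and the only zeros of $\sinh\psi_0$ on the unit circle are $\sigma=\pm1$. They are simple if $\rho\ne\pm\rho_c$. If $\rho=\rho_c$, the zero at $1$ is triple and the zero at $-1$ is simple.
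\end{lemma}

\begin{proof}
We have $e_{m+1}-e_{m-1}=(\xi-1)\xi^m(1-\xi^{-2m-1})>0$. So each $c_k$ has non-negative coefficients, and every positive power of $\rho$ has a positive coefficient in
\[
c(\rho):=\sum_{k\ge1}c_k=\sum_{m\ge0}(e_{m+1}-e_{m-1})\frac{\rho^{2m+1}}{1-\rho^{2m+1}} .
\]
Moreover $c(\rho_c)=(\xi-1)\sum_{m\ge0}\xi^{-m-1}=1$. This proves the bound. For real $\theta\notin\pi\mathbb Z$, we deduce
\[
|\psi_0(i\theta)-i\theta|\le|\sin\theta|<\operatorname{dist}(\theta,\pi\mathbb Z),
\]
so $\psi_0(i\theta)\notin i\pi\mathbb Z$. The derivative of $\psi_0$ at $\sigma=\pm1$ is $1-c(\pm\rho)$, which vanishes only for $\pm\rho=\rho_c$. For $\rho=\rho_c$, the third derivative at $\zeta=0$ is $-\sum k^2c_k<0$.
\end{proof}

\subsection{The higher terms}

Let $f$ be meromorphic near the unit circle, with no poles on it except possibly $\pm1$. Let $f_k$ be its Laurent coefficients just outside the circle. Define
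\[
\mathcal Sf=\frac{f_0}{1-g}+\sum_{k\ge1}\frac{f_k+f_{-k}}{\Delta_k}(\sigma^{-k}+p^{2k}\sigma^k),
\qquad H=\mathcal S\,\frac{\sigma+1}{\sigma-1}.
\]

\begin{lemma}\label{l:lin}
The function $\mathcal Sf$ is the only $L$ of the form \eqref{e:adm} for which $L-gL^*-f$ is odd and holomorphic near the unit circle. For $\rho$ in a neighbourhood of $\{0<|\rho|\le\rho_c\}$, there is exactly one admissible $L$ such that $(\sigma-\sigma^{-1})(L-gL^*-f)$ is regular. It is
\begin{equation}\label{e:sol}
L=\mathcal Sf+a_+H(\sigma)+a_-H(-\sigma),
\end{equation}
where $a_\pm$ are linear combinations of $\mathcal Sf(1/\rho)$ and $\mathcal Sf(-1/\rho)$ with coefficients holomorphic in $\rho$.
\end{lemma}

\begin{proof}
A Laurent series converging just outside the circle is odd and holomorphic across it if and only if its coefficients of $\sigma^k$ and $\sigma^{-k}$ sum to zero for every $k$. For $L-gL^*$ this sum is $\Delta_k\ell_k$, where $\Delta_0=2-2g$. This proves the first claim.

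The second condition allows us to add multiples of $\frac{\sigma+1}{\sigma-1}$ and $\frac{\sigma-1}{\sigma+1}$ to $f$, which gives \eqref{e:sol}. It remains to impose $L(\pm1/\rho)=0$. We have
\begin{equation}\label{e:H}
(g-1)H(\pm1/\rho)=-1+\sum_{k\ge1}(\pm1)^kc_k .
\end{equation}
So the determinant of this system is a non-zero multiple of $(1-\sum_{k\text{ even}}c_k)\sum_{k\text{ odd}}\gamma_k$. Since $|\rho|\le1/\xi<0.27$, formula \eqref{e:gamma} gives $|\gamma_1|>0.7|\rho|$, and $|\gamma_k|<1.1|\rho|^k$ for $k\ge3$. Hence the second factor is non-zero. The first is non-zero because $\sum|c_k|\le1$ and $c_1\neq0$.
\end{proof}

We look for $Y=Y_0e^L$, where $L=\sum_{r\ge1}L_rw^r$ has admissible coefficients. Put
\[
V=\log W+gL^*,\qquad Q=(\cosh(w\partial)-1)V,\qquad
\psi=\sum_{r\ge0}\psi_rw^r=\psi_0+L-gL^* .
\]
The series $V$ and $Q$ have regular coefficients. Since $Y=e^{V+\psi}$ and $z(Y^*)^{2g}=e^{2V}$, we get
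\begin{equation}\label{e:P}
\mathcal E=e^{V+\sinh(w\partial)V}\,P,
\qquad
P=\exp(e^{w\partial}\psi+Q)+\exp(-e^{-w\partial}\psi-Q).
\end{equation}
Thus we need every $P_r=[w^r]P$ to be regular. This is true for $P_0=2\cosh\psi_0$. For $r\ge1$,
\begin{equation}\label{e:Pr}
P_r=2\sinh\psi_0\cdot(L_r-gL_r^*)+N_r .
\end{equation}
Here $N_r$ is a polynomial in $e^{\pm\psi_0}$, in derivatives of $\psi_0$ and $\log W$, and in $\partial^jL_i$ and $\partial^jL_i^*$ with $1\le i<r$. In each of its monomials the indices $i$ sum to at most $r$.

\begin{proposition}\label{p:cont}
Whenever $\sinh\psi_0/\sinh\zeta$ has no zero on the unit circle, define $L_r$ recursively by Lemma~\ref{l:lin} with $f=-N_r/(2\sinh\psi_0)$. For small $\rho>0$, the series $Y_0e^L$ is the series $Y$ of Lemma~\ref{l:unique}. For $r\ge1$, the function $J_r$ is holomorphic in $p$ on a neighbourhood of $\{|p|\le p_c\}\setminus\{p_c\}$.
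\end{proposition}

\begin{proof}
By induction, $L_r$ is meromorphic near the unit circle with poles on it only at $\pm1$. So the recursion is well defined, and every $P_r$ is regular.

As $\rho\to0^+$, the interval $I$ shrinks to $\{1\}$. With $s=\rho\sigma$ in a compact subset of $\mathbb C\setminus\{0,1\}$, we have $x\to\frac{1+s}{1-s}$ and $Y_0\to\frac{-2s}{1-s}$. By the maximum principle, $Y_0-1+x\to0$ uniformly for $|x-1|\ge\frac14$. Hence conditions (i) and (ii) of Lemma~\ref{l:unique} hold.

By Lemma~\ref{l:zeros} and \eqref{e:sol}, $J(L_r)$ is holomorphic near every $\rho\ne\pm\rho_c$ with $0<|\rho|\le\rho_c$. For small $\rho>0$ it equals $J_r(\rho^2/\Phi(\rho^2))$. It is therefore an even function of $\rho$, holomorphic at $0$.
\end{proof}

\begin{proposition}\label{p:F}
Let $\Theta=\mathcal S(u/2)$ and $M=\partial\Theta$. Then $z\partial_z\psi_0=M-gM^*-\frac12$, the derivative being taken at fixed $x$. Moreover $zJ_0'(z)=J(M)=F(p)$, where
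\begin{equation}\label{e:F}
F(p)=4\sum_{k\text{ odd}}\frac{p^k(1+p^k)}{k(1-p^k)(1-2gp^k+p^{2k})} .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to consider small $\rho>0$. The function $\tilde M=z\partial_z\log Y_0$ is admissible. Since $e^{2\psi_0}=Y_0^2/(z(Y_0^*)^{2g})$, we have $z\partial_z\psi_0=\tilde M-g\tilde M^*-\frac12$. Differentiating the regular function $\cosh\psi_0$ shows that $\tilde M$ solves the problem of Lemma~\ref{l:lin} with $f=\frac12$.

Applying $\partial$ to the odd holomorphic function $\Theta-g\Theta^*-u/2$ shows that $M$ solves the same problem. So $\tilde M=M$. By \eqref{e:u},
\begin{equation}\label{e:Theta}
\Theta=\mathrm{const}+\sum_{k\text{ odd}}\frac{2\rho^k(\sigma^{-k}+p^{2k}\sigma^k)}{k(1-p^k)\Delta_k},
\end{equation}
and $J(M)=\Theta(1/\rho)-\Theta(-1/\rho)=F(p)$.
\end{proof}

\section{Analysis at the point of coalescence}\label{s:crit}

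Define positive constants, all sums being evaluated at $\rho=\rho_c$:
\begin{equation}\label{e:const}
\alpha=\frac16\sum_{k\ge1}k^2c_k,\quad
\beta=4\sum_{k\text{ odd}}\frac{k\rho^k}{1-p^k},\quad
\Sigma=\sum_{k\text{ odd}}\gamma_k,\quad
\omega=\frac{\alpha\beta}{12\Sigma},\quad
\nu=\frac4{\alpha\beta}.
\end{equation}
Fix a small $\varepsilon>0$ such that, for $\rho=\rho_c$, the only zeros of $\sinh\psi_0$ in $|\Real\zeta|\le\varepsilon$ are $\sigma=\pm1$. For $\rho$ near $\rho_c$, the triple zero splits into $\zeta=0$ and $\zeta=\pm\delta$. The Weierstrass preparation theorem and \eqref{e:u} give
\begin{equation}\label{e:cubic}
\psi_0=\zeta(\delta^2-\zeta^2)\big(\alpha+O(|\zeta|^2+|\delta|^2)\big),
\qquad
u_\zeta=\zeta\big(\beta+O(|\zeta|^2+|\delta|^2)\big).
\end{equation}
This is the cubic phase with two merging critical points. Since $1-c(\rho)$ has a simple zero at $\rho_c$, the quantity $\delta^2$ is a local coordinate for $\rho$, positive when $\rho<\rho_c$. The functions $L_r$ are defined for all small $\delta$ with $\Real\delta>0$.

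\subsection{The critical direction}

\begin{lemma}\label{l:K}
Let $\rho=\rho_c$ and $K=\partial H$. Then $K\sim-2/(\beta\zeta^3)$ as $\zeta\to0$, and $J(K)=4\Sigma$. If $L$ is admissible and $\sinh\psi_0\cdot(L-gL^*)$ is regular, then $L$ is a multiple of $K$.
\end{lemma}

\begin{proof}
The function $H-gH^*$ is odd. Its only pole on the unit circle is $\sigma=1$, with principal part $2/\zeta$. Hence $K$ is admissible and $K-gK^*$ is odd, with the stated triple pole at $1$ and at most a simple pole at $-1$. By \eqref{e:H}, $J(K)=H(1/\rho)-H(-1/\rho)=4\Sigma$.

By Lemma~\ref{l:zeros}, $L-gL^*$ is odd, with poles of order at most $3$ at $1$ and at most $1$ at $-1$. After we subtract a multiple of $K$ from $L$, both poles are at most simple. Lemma~\ref{l:lin} with $f=0$ shows that the difference is zero.
\end{proof}

\begin{lemma}\label{l:zero}
As $\delta\to0$, we have $1-\kappa z=\omega\delta^4+O(\delta^6)$ and $F(p)=F(p_c)-\frac43\Sigma^2\delta^2+O(\delta^4)$.
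\end{lemma}

\begin{proof}
Let a dot denote the derivative in $\delta^2$ at fixed $\zeta$. The derivative at fixed $x$ is $\mathcal Df=\dot f-\dot u\,\partial f$, and it preserves regularity and admissibility. By \eqref{e:Theta}, $M$ is holomorphic in $\rho$ at $\rho_c$. It has a simple pole at $\zeta=0$, whose residue at $\rho_c$ is $-2\Sigma/\beta$. Proposition~\ref{p:F} gives
\begin{equation}\label{e:D}
\mathcal D\psi_0=(\dot z/z)\,(M-gM^*-\tfrac12).
\end{equation}
At $\delta=0$ we have $\dot z=0$, so $\mathcal D\psi_0=0$. By \eqref{e:cubic}, the coefficient of $\zeta$ in this equation gives $\dot u=-\beta/3$ at $\zeta=\delta=0$. For small $\delta\neq0$, the residues at $\zeta=0$ in \eqref{e:D} then give
\[
\frac{\alpha\delta^2}3\sim-\frac{2\Sigma}\beta\cdot\frac{\dot z}z .
\]
Thus $\dot z/z\sim-2\omega\delta^2$, which proves the first expansion.

Apply $\mathcal D$ at $\delta=0$ to the regular function $\sinh\psi_0\cdot(M-gM^*-\frac12)$. Since $\mathcal D\psi_0=0$ there, Lemma~\ref{l:K} applies to $\mathcal DM$. Its triple pole is that of $-\dot u\,\partial M\sim2\Sigma/(3\beta\zeta^3)$. So $\mathcal DM=-\Sigma K/3$, and $\dot F=J(\mathcal DM)=-\frac43\Sigma^2$.
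\end{proof}

\subsection{The singularities of all orders}

Let $\mathcal C$ be the ring of functions of $(\sigma,\delta)$, for $|\Real\zeta|<\varepsilon$ and $\delta$ near $0$, that become holomorphic after multiplication by a power of $\delta(\sigma^2-1)(\sigma-e^{-\delta})$. It is stable under $\partial$.

We measure a meromorphic function $f$ in two ways. The order $\ord f$ is the lowest power of $\delta$ in its expansion at a fixed generic $\sigma$. The valuation $\val f$ is the degree of its lowest homogeneous part at $(\zeta,\delta)=(0,0)$. If $f\in\mathcal C$ is expanded first in $\delta$ and then in $\zeta$, every monomial has total degree at least $\val f$.

\begin{lemma}\label{l:ind}
For every $r\ge1$, the function $L_r$ extends to an element of $\mathcal C$, and there is a constant $\Lambda_r$ such that
\[
\val L_r\ge3-5r,\qquad \ord L_r\ge\min(0,6-5r),\qquad [\delta^{6-5r}]L_r=\Lambda_rK .
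\]
Let $\Psi_r$ be the homogeneous part of $L_r$ of degree $3-5r$, and let $\Psi_0=\alpha\zeta(\delta^2-\zeta^2)$. Then
\begin{equation}\label{e:hom}
\sum_{i=0}^r\Psi_i\Psi_{r-i}+\frac2{\beta\zeta}\,\partial_\zeta\Psi_{r-1}
\end{equation}
is an even polynomial in $\zeta$.
\end{lemma}

\begin{proof}
We use induction on $r$. Along the way we show that $L_r^*$ is $\delta^{\ord L_r}$ times a holomorphic function. In particular $\val L_r^*\ge4-5r$, so $\Psi_r$ is also the homogeneous part of $\psi_r$ of degree $3-5r$.

\textbf{Step 1: the source term.} In a monomial of $N_r$, only factors with index $i\ge2$ can have negative order. A single such factor has order at least $6-5(r-1)$. Two or more have total order at least $12-5r$. Hence
\begin{equation}\label{e:ordN}
\ord N_r\ge\min(0,11-5r)\ge4-5r .
\end{equation}
Give $fw^i$ the weight $\val f+5i$, and omit all $L_i$ with $i\ge r$ in \eqref{e:P}. Then $\psi$ has weight at least $3$, and $w\partial$ raises weights by at least $3$. Since $\partial$ preserves regularity, $Q$ has weight at least $10$. Expanding the exponentials gives
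\[
P=2+2w\,\partial\psi+\psi^2+(\text{terms of weight at least }9).
\]
So $\val N_r\ge6-5r$. Its homogeneous part of that degree is \eqref{e:hom} without the terms $i=0$ and $i=r$.

\textbf{Step 2: the valuation of $L_r$.} The function $f=-N_r/(2\sinh\psi_0)$ has $\val f\ge3-5r$ and $\ord f\ge4-5r$. Write $f=f^{\rm in}+f^{\rm out}+f^{\rm hol}$. Here $f^{\rm in}$ is the sum of the principal parts in $\sigma$ at $1$, $-1$ and $e^{-\delta}$, and $f^{\rm out}$ is the principal part at $e^\delta$.

The coefficients of these principal parts are meromorphic in $\delta$. Those at $-1$ are $O(\delta^{4-5r})$. For $\sigma_0\in\{1,e^{\pm\delta}\}$, Cauchy's estimate on a circle of radius $|\delta|/3$ shows that the coefficient of $(\sigma-\sigma_0)^{-j}$ is $O(\delta^{3-5r+j})$. Thus $f^{\rm in}$ and $f^{\rm out}$ have valuation at least $3-5r$, and all three summands have order at least $4-5r$.

For $\Real\delta>0$, the Laurent coefficients $f_k$ are obtained by expanding $f^{\rm in}$ at $\infty$, $f^{\rm out}$ at $0$, and $f^{\rm hol}$ on the unit circle. This recipe continues them meromorphically to a disc around $\delta=0$, with $f_k=O(|\delta|^{4-5r}e^{\varepsilon|k|/2})$. Since $1/\Delta_k=1+O(p^k)$ and $\varepsilon$ is small,
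\[
\mathcal Sf=f^{\rm in}(\sigma)+f^{\rm out}(1/\sigma)+\delta^{4-5r}\cdot(\text{holomorphic}).
\]
The coefficients $a_\pm$ in \eqref{e:sol} are $O(\delta^{4-5r})$, and $H$ has only a simple pole. Therefore $L_r\in\mathcal C$ and $\val L_r\ge3-5r$.

The same bound on $f_k$ shows that $\delta^{5r-4}L_r$ is holomorphic for $e^{\varepsilon/2}<|\sigma|<e^{-\varepsilon/2}|p|^{-2}$. By the identity theorem, $L_r$ is divisible by $\delta^{\ord L_r}$ on this whole annulus. This proves the claim on $L_r^*$. It also shows that the lowest coefficient of $L_r$ in $\delta$ is admissible for $\rho=\rho_c$, since a coefficient of an element of $\mathcal C$ has poles only at $\pm1$.

\textbf{Step 3: the function $P_r$.} It lies in $\mathcal C$ and is regular for $\Real\delta>0$. Being even with no pole at $e^\delta$, it has none at $e^{-\delta}$. So $P_r$ is a power of $\delta$ times an even holomorphic function. By Step~1 and \eqref{e:Pr}, its homogeneous part of degree $6-5r$ is \eqref{e:hom}. This part is therefore an even polynomial in $\zeta$.

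\textbf{Step 4: the order of $L_r$.} Suppose that $m=\ord L_r$ is less than $\ord N_r$. Take the coefficient of $\delta^m$ in \eqref{e:Pr}. By Lemma~\ref{l:K}, $[\delta^m]L_r$ is a non-zero multiple of $K$. The monomial $\delta^m\zeta^{-3}$ then occurs in $L_r$, so $m-3\ge3-5r$.

For $r\ge2$, \eqref{e:ordN} gives $\ord N_r>6-5r$. The remaining claims follow, with $\Lambda_r=0$ if $\ord L_r>6-5r$.

For $r=1$ we have $\ord N_1\ge0$, and the argument excludes $m<0$. Both $\rho$ and $N_1$ depend only on $\delta^2$. So $[\delta^1]L_1$ is admissible for $\rho=\rho_c$, and the coefficient of $\delta^1$ in \eqref{e:Pr} shows that Lemma~\ref{l:K} applies to it.
\end{proof}

\begin{proposition}\label{p:sing}
For $r\ge1$, the function $J_r$ is meromorphic in $\delta$ at $0$. Up to an additive constant when $r=1$,
\[
J_r=-4\Sigma\,E_r\,\nu^{r-1}\delta^{6-5r}+O(\delta^{7-5r}).
\]
\end{proposition}

\begin{proof}
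Meromorphy follows from Step~2 above. By Lemmas~\ref{l:K} and~\ref{l:ind}, it remains to prove $\Lambda_r=-E_r\nu^{r-1}$.

Each $\Psi_r$ is rational, with a denominator made of $\delta$, $\zeta$ and $\zeta+\delta$. Set $\delta=1$. By homogeneity, expansion in $\delta$ becomes expansion at $\zeta=\infty$. Lemma~\ref{l:ind} thus gives
\[
\Psi_1=\frac{\mathrm{const}}{\zeta^2}-\frac{2\Lambda_1}{\beta\zeta^3}+O(\zeta^{-4}),
\qquad
\Psi_r=-\frac{2\Lambda_r}{\beta\zeta^3}+O(\zeta^{-4})\quad(r\ge2).
\]
So \eqref{e:hom} equals $\mathrm{const}\cdot\zeta+4\alpha\Lambda_r/\beta+O(1/\zeta)$. Being an even polynomial, it is the constant $4\alpha\Lambda_r/\beta$.

Put $s=\zeta^2-1$ near $\zeta=1$, and write $\Psi_r=-\alpha\nu^r\tilde\varphi_r(s)$. Then $\tilde\varphi_0=s\sqrt{1+s}$, every $\tilde\varphi_r$ is holomorphic at $s=0$, and
\[
\sum_{i=0}^r\tilde\varphi_i\tilde\varphi_{r-i}-\tilde\varphi_{r-1}'=\nu^{1-r}\Lambda_r .
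\]
The uniqueness in \eqref{e:ric} completes the proof.
\end{proof}

\section{Asymptotics of the Betti numbers}\label{s:asym}

We now carry out the external coefficient extraction. By Propositions~\ref{p:cont}, \ref{p:F} and~\ref{p:sing}, applied with $p=T(z)$, the functions $zJ_0'(z)$ and $J_r(z)$ for $r\geq1$ are analytic in a $\Delta$-domain at $z=1/\kappa$. By Lemma~\ref{l:zero},
\[
\delta=\Big(\frac{1-\kappa z}\omega\Big)^{1/4}\big(1+O(|1-\kappa z|^{1/2})\big).
\]
The transfer theorems \cite[Theorems~VI.1 and~VI.3]{FS} apply in such a domain. They turn $(1-\kappa z)^{-b}$ into $\kappa^nn^{b-1}(1/\Gamma(b)+O(1/n))$, and $O(|1-\kappa z|^{-b})$ into $O(\kappa^nn^{b-1})$.

\subsection{The total Betti number}

\begin{theorem}\label{t:total}
Let $g\ge2$, let $\mu$ be the M\"obius function, and let $F$ be given by \eqref{e:F}. Then
\[
\dim H^*(\mathcal M_n;\mathbb Q)=\frac1{n^3}\sum_{\substack{k\mid n\\ k\text{ odd}}}\mu(k)\,[p^{n/k-1}]\,F'(p)\,\Phi(p)^{n/k}.
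\]
With the constants \eqref{e:const}, as $n\to\infty$,
\[
\dim H^*(\mathcal M_n;\mathbb Q)\sim\frac{2\Sigma^2}{3\sqrt{\pi\omega}}\;\kappa^n n^{-7/2}.
\]
\end{theorem}

\begin{proof}
By \eqref{e:Jr} and Proposition~\ref{p:F}, $\sum_nn^2B_n(1)z^n=F(T(z))$. Lagrange inversion gives $n^3B_n(1)=[p^{n-1}]F'\Phi^n$. Since $A_m(-1)=0$, formula \eqref{e:AB} reads
\[
B_n(1)=\sum_{k\mid n,\ k\text{ odd}}k^{-3}A_{n/k}(1).
\]
M\"obius inversion gives the exact formula. Lemma~\ref{l:zero} and the transfer theorems give
\begin{equation}\label{e:B1}
B_n(1)=\frac{2\Sigma^2}{3\sqrt{\pi\omega}}\,\kappa^nn^{-7/2}\big(1+O(n^{-1/2})\big).
\end{equation}
Finally, $\kappa>1$ and $0\le A_m(1)\le B_m(1)$, so $A_n(1)=B_n(1)+O(\kappa^{n/2})$.
\end{proof}

\subsection{The limit law}

\begin{theorem}\label{t:law}
Let $g\ge2$ and $\tau=\omega^{1/4}/(3\Sigma)$. For every $r\ge1$,
\[
\mathbb E\Big(\frac{X_n}{\tau n^{5/4}}\Big)^r=-\frac{18\sqrt\pi\;r!\,E_r}{\Gamma\big(\frac{5r-6}4\big)}+O(n^{-1/4}).
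\]
The limits are the moments of a unique law, which does not depend on $g$, and $X_n/(\tau n^{5/4})$ converges to it in distribution. No affine rescaling of $X_n$ converges to the Airy distribution or to a non-degenerate Gaussian.
\end{theorem}

\begin{proof}
We have $1/\nu=3\omega\Sigma$ and $\nu\omega^{5/4}=\tau$. Proposition~\ref{p:sing} therefore gives
\[
[z^n]J_r=\frac{12\Sigma^2}{\sqrt\omega}\,\kappa^nn^{-5/2}\,(\tau n^{5/4})^r
\Big(-\frac{E_r}{\Gamma(\frac{5r-6}4)}+O(n^{-1/4})\Big).
\]
By \eqref{e:Jr}, $n[w^r]B_n(e^w)$ is $[z^n]J_r$ plus a fixed combination of the $[z^n]J_i$ with $i<r$. So it satisfies the same estimate.

Each $A_m$ has non-negative coefficients and degree at most $d_m$. Hence the terms $k\ge2$ of \eqref{e:AB} contribute only $n^{O(1)}\kappa^{n/2}$ to $[w^r]B_n(e^w)$. Since $r!\,[w^r]A_n(e^w)=A_n(1)\,\mathbb EX_n^r$, division by \eqref{e:B1} gives the moments.

By Lemma~\ref{l:BW}, the limiting moments are at most $c^rr!$ for some $c$. They therefore determine a unique law, and convergence in distribution follows.

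Let $X$ have this law. Recurrence \eqref{e:ric} gives $E_1=1$, $E_2=-\frac{11}{16}$ and $E_3=-\frac{465}{256}$, so
\[
\mathbb EX=\frac{9\sqrt\pi}{2\,\Gamma(3/4)},\qquad
\mathbb EX^2=\frac{99\sqrt\pi}4,\qquad
\mathbb EX^3=\frac{12555\sqrt\pi}{64\,\Gamma(9/4)} .
\]
Thus $X$ has variance $1.50\ldots$ and skewness $0.97\ldots$. The Airy law, normalised as the area under a Brownian excursion, has moments $\sqrt{\pi/8}$, $5/12$ and $15\sqrt{2\pi}/128$. Its skewness is $0.70\ldots$, and that of a Gaussian is zero. The last claim follows from the convergence of types theorem.
\end{proof}

\section{Numerical results}

For $g=2$ we have $\rho_c=2-\sqrt3$ and
\[
\kappa\approx118.09,\quad \alpha\approx0.3353,\quad\beta\approx1.4163,\quad
\Sigma\approx0.4208,\quad\omega\approx0.0941,\quad\tau\approx0.4387 .
\]
The two formulas of Theorem~\ref{t:total} compare as follows.
\begin{center}
\begin{tabular}{l|rrr}
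$n$ & $1$ & $2$ & $3$\\ \hline
exact formula & $16$ & $224$ & $6864$\\
ratio to the asymptotic formula & $0.62$ & $0.84$ & $0.90$
\end{tabular}
\end{center}
As a check, the known polynomials $A_1(t)=(1+t)^4$ and
\[
A_2(t)=(1+t)^4(2+4t+2t^2+4t^3+t^4+t^6)
\]
take the values $16$ and $224$ at $t=1$. For general genus, the exact formula gives $A_2(1)=2^{4g-3}(2g^2-g+1)$.

\section{Discussion and open problems}

The weak Hard Lefschetz theorem of~\cite{HRV15} shows that the even and the odd Betti numbers of $\mathcal M_n$ grow up to degree $d_n/2\sim(g-1)n^2$. Theorem~\ref{t:law} shows that almost all of the cohomology lies far beyond this range, at distance of order $n^{5/4}$ from the top degree.

Our theorem describes sums of Betti numbers over windows of width proportional to $n^{5/4}$. It does not estimate an individual Betti number. A local limit theorem would require control of the functional equation for all $|t|=1$, and we leave this open. We also do not determine whether $X$ has a density, or the form of its tails. Finally, it would be interesting to know whether the same law governs parabolic Higgs bundles, and what happens when the genus grows with the rank.

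\end{document}
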